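\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\cal O}}

\begin{document}

\begin{center} \large \bf Three-dimensional quartics are birationally\\
solid outside codimension eight
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We prove that the complex quartic three-folds birational to a conic
bundle or a del Pezzo fibration form a set of codimension exactly 8 in
the space of all quartics. Outside a closed subset of codimension 8 we
find all Mori fibre spaces birational to a quartic: there are one or
two of them. Maximal singularities are excluded by counting the moduli
of the Sarkisov links that they would produce.

Bibliography: 26 items.
\end{quote}

\section*{Introduction}

{\bf 0.1. The main result.} We work over ${\mathbb C}$. Let
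${\cal P}=\PP^{69}$ be the space of quartics $X=\{F=0\}\subset\PP^4$.
An irreducible quartic is {\it birationally solid} if it is birational
neither to a conic bundle nor to a del Pezzo fibration. In particular,
it is then non-rational.

{\bf Theorem 0.1.} {\it The closure of the set of quartics that are not
birationally solid has codimension exactly $8$ in ${\cal P}$.}

A family of codimension 8 is easy to exhibit. The quartics
$$
x_0^2x_1x_2+x_0(x_1q+x_2q')+q_4=0,\qquad q,q',q_4\in{\mathbb C}[x_1,\dots,x_4],
$$
have a double point of rank 2 (four conditions), at which the cubic
term vanishes on the kernel of the quadratic term (four more). On
setting $y=x_0x_1$, the section $x_2=\lambda x_1$ becomes the del Pezzo
surface $\lambda y^2+y(q+\lambda q')+q_4=0$ of degree 2. These are the
quartics with a $cA_3$ point, cf.\ \cite{AK}.

The content of Theorem 0.1 is that no larger family exists. We prove a
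more precise statement. If $X$ has a double point $o$ of rank at most
2, write
$$
F=x_0^2\ell_1\ell_2+x_0q_3+q_4
$$
with forms $\ell_1,\ell_2,q_3,q_4$ in $x_1,\dots,x_4$. Following
\cite{CM}, set
\begin{equation}\label{Y}
Y=\{\ell_1y_2+\ell_2y_1+q_3=y_1y_2-q_4=0\}\subset\PP(1,1,1,1,2,2).
\end{equation}
The substitution $y_1=x_0\ell_1$ gives a birational map
$X\dashrightarrow Y$.

{\bf Theorem 0.2.} {\it There is a closed subset
${\cal B}\subset{\cal P}$ of codimension $8$ such that every quartic
$X\notin{\cal B}$ is factorial and terminal, has at most one double
point of rank $\leqslant2$, and satisfies the following.

{\rm (i)} If there is no such point, then $X$ is birationally rigid:
every Mori fibre space birational to $X$ is isomorphic to $X$.

{\rm (ii)} If there is such a point, then up to isomorphism exactly two
Mori fibre spaces are birational to $X$, the Fano three-folds $X$ and
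$Y$.}\vspace{0.3cm}

{\bf 0.2. Moduli of weak Fano three-folds.} Let $W$ be a projective
terminal three-fold. Each singular point $p$ has a local
$\QQ$-smoothing, a deformation into quotient points
$\frac1{r_i}(1,-1,b_i)$ with $0<b_i\leqslant r_i/2$. These points form
the basket of $W$ \cite{Re}. Let $\mu_p$ be the third Betti number of
the nearby fibre (the Milnor number, if $p$ is Gorenstein). With $e$
the topological Euler characteristic, set
$$
\delta(W)=\sum(r_i-1),\qquad \sigma(W)=\sum b_i,\qquad
\tilde e(W)=e(W)-\sum\mu_p .
$$
These numbers are constant in $\QQ$-Gorenstein families.

{\bf Theorem 0.3.} {\it If $-K_W$ is nef and big and the
pluri-anticanonical morphism contracts no divisor, then}
$$
\dim{\rm Ext}^1(\Omega_W,\OO_W)-\dim{\rm Aut}\,W\leqslant
d(W):=22-\tfrac12\tilde e(W)-\delta(W)-h^0(-K_W).
$$

Every Sarkisov link from $X$ or $Y$ passes through such a three-fold.
If the link exists in codimension $\leqslant7$, then $W$ has at least
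38 moduli, so its basket is small. The Riemann-Roch formula then
produces forms of degree at most 3 that vanish to high order along the
maximal singularity, and these can be examined directly.\vspace{0.3cm}

{\bf 0.3. The structure of the paper.} In \S 1 we describe $X$ and $Y$,
reduce Theorem 0.2 to a statement about mobile linear systems, and list
the extractions to be considered. In \S 2 we prove Theorem 0.3 and
derive its numerical consequences. The untwisting maps are constructed
in \S 3. The remaining extractions are excluded in \S 4 (curves) and
\S 5 (points).\vspace{0.3cm}

{\bf 0.4. Birational geography and earlier work.} Birational rigidity
was proved for smooth quartics by Iskovskikh and Manin \cite{IM}, for
general one-nodal quartics by Pukhlikov \cite{P89}, and for factorial
nodal quartics by Mella \cite{Me}. Pukhlikov treated general quartics
with a point of rank 3 (codimension 2) in \cite{P24}, and general
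members of two families of codimension 3 in \cite{P25}, the paper from
which the present work started. For a general quartic with a point of
rank 2 (codimension 4), Theorem 0.2(ii) is the theorem of Corti and
Mella \cite{CM}. Further non-rigid quartics are constructed in
\cite{AK}.

In \cite[Subsection 0.4]{P24} Pukhlikov asked up to which codimension
results of this type can hold. Since the quartics containing a plane
are fibred into cubic surfaces and have codimension 9, he suggested the
range $\leqslant8$. Our theorems show that the exact range is
$\leqslant7$. It contains all special positions of lines, planes and
singular points up to that codimension, as well as the general quartic
with a point of rank 1. We do not determine whether the family of
Subsection 0.1 is the only non-solid one of codimension 8.

The involutions of \S 3 go back to \cite{P89,CPR,CM,Me}. For
quasi-smooth Fano three-folds with a K3 anticanonical section, the
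number of moduli was expressed through $h^{1,2}$ by Brown and
Fatighenti \cite{BF}. Our use of a vanishing theorem in deformation
theory follows Namikawa and Steenbrink \cite{NS} and Sano \cite{Sa}.
The formula relating $\sigma$ to the anti-plurigenera is taken from
\cite{CC}.


\section{The two models and their extractions}

In this section we reduce Theorem 0.2 to the study of seven types of
extremal extractions.\vspace{0.3cm}

{\bf 1.1. Singularities and factoriality.} Call a subset of ${\cal P}$
{\it negligible} if its closure has codimension $\geqslant8$. We shall
discard finitely many negligible sets, and ${\cal B}$ is the closure of
their union. In particular, when $X$ is found to belong to a specific
irreducible family of codimension 7, we may assume that it is general
in that family.

{\bf Proposition 1.1.} {\it Outside a negligible set, $X$ is factorial
and is of one of three types:

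{\rm (1)} all its singular points are $A_k$ points
$xy+z^2+w^{k+1}=0$;

{\rm (2)} one singular point $o$ is $xy+\phi(z,w)=0$ with $\phi$ of
type $D_k$, $E_6$ or $E_7$, and the others are $A_k$ points;

{\rm (3)} $X$ is a general quartic with a double point $o$ of rank $1$.}

In type (3) we take $\ell_1=\ell_2$. Here $o$ is the only singularity,
and the plane cubic $\ell_1=q_3=0$ is smooth.

{\bf Proof.} Points of rank $\leqslant1$ occur in an irreducible family
of codimension 7. Points of rank 2 with ${\rm mult}\,\phi\geqslant4$,
or of type $E_8$ or worse, occur in codimension 8. A tangent vector at
a general point of a family of quartics with a singular curve is a
quartic form vanishing on that curve. A curve other than a line imposes
at least 9 conditions, and double lines occur in codimension 11. So,
leaving type (3) aside, we may assume that all singularities are
simple.

Let $\Xi$ be the Jacobian scheme of $X$. Tangent vectors to an
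equisingular family vanish on $\Xi$. Since $\Xi$ is finite and cut out
by cubics, it meets each line in length $\leqslant3$. A scheme of
length $\leqslant2m+1$ with no collinear subscheme of length $m+2$
imposes independent conditions on forms of degree $m$
\cite[Lemma 34]{BGI}. Taking $m=4$, we may assume that $\Xi$ has length
$\leqslant7$, which gives (1) or (2). Taking $m=3$, we see that cubics
surject onto $\OO_\Xi$.

By \cite{Di}, the primitive part of $H^4(X,{\mathbb C})$ is the
cokernel of
$H^4(\PP^4\setminus X)\to\bigoplus_pH^4(B_p\setminus X)$, where the
$B_p$ are small balls around the singular points. For a simple
singularity $f=0$ the local group is spanned by the forms $g\,dx/f^2$,
and the class of such a form depends only on $g$ modulo the Jacobian
ideal. The global forms with a double pole correspond to cubics. Hence
$b_4(X)=1$ and $X$ is factorial. In type (3) the section $x_0=0$ is an
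arbitrary quartic surface, so the Noether-Lefschetz argument of
\cite[Remark 1.2]{CM} applies. Q.E.D.\vspace{0.3cm}

{\bf 1.2. The second model.} Let $X$ be of type (2) or (3). The two
points $o_1,o_2\in Y$ where all $x_i$ vanish are of type
$\frac12(1,1,1)$. Let $X^+\to X$ be the blow-up of $o$ with weights
$(2,1,1,1)$, where $\ell_1$ has weight 2.

{\bf Proposition 1.2.} {\it The variety $Y$ is a terminal Fano
three-fold with ${\rm Cl}\,Y={\mathbb Z}K_Y$ and $(-K_Y)^3=3$. The
blow-up of one of the points $o_i$ is the flop of $X^+$. The other
singularities of $Y$ are $A_k$ points, and in type {\rm (3)} there are
none.}

{\bf Proof} (cf.\ \cite{CM}). On the exceptional divisor, $X^+$ has one
point $\frac12(1,1,1)$. In type (2) it may also have points
$xy+\phi'=0$, where $\phi'$ is the strict transform of $\phi$ and has
multiplicity $\leqslant2$. Both $X^+$ and the blow-up of the
$y_2$-point of $Y$ map crepantly onto
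$$
\{\ell_2y_1^2+q_3y_1+\ell_1q_4=0\}\subset\PP(1,1,1,1,2).
$$
Both maps are isomorphisms outside the set $\ell_1=y_1=q_3=q_4=0$. This
set is finite, because the section $\ell_1=0$ of $X$ is irreducible and
$\ell_1\nmid q_3$. So the two varieties are related by a flop, which
preserves $\QQ$-factoriality and the singularities \cite{Ko}. The class
group of each is generated by $K$ and its exceptional divisor. Q.E.D.

The same holds with the indices 1 and 2 interchanged. The
one-dimensional fibres of the projection
$\pi\colon Y\dashrightarrow\PP^3$ consist of {\it half-lines}
$\ell_i=y_i=q_3=q_4=0$, of degree $\frac12$, and of conics
$y_1y_2=q_4$ over the points $\ell_1=\ell_2=q_3=0$, of degree 1. Such a
conic may split into two half-lines, which meet at a {\it cross point}
$$
\ell_1=\ell_2=y_1=y_2=0 .
$$
Quartics of type (2) with a cross point have codimension 5. The cross
point is singular when $dq_3\wedge dq_4=0$ there, which gives an
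irreducible family of codimension 7. Hence we may assume that a
singular cross point is a node at which $dq_3\neq0$.\vspace{0.3cm}

{\bf 1.3. Maximal singularities.} From now on $V$ and $V'$ stand for
$X$ or, in types (2) and (3), for $Y$. Set $H=-K_V$. Let
$\Sigma\subset|nH|$ be a mobile linear system. An exceptional divisor
$E$ over $V$ of discrepancy $a$ is a {\it maximal singularity} of
$\Sigma$ if
$$
\nu={\rm ord}_E\Sigma>na .
$$

{\bf Theorem 1.1.} {\it If $\Sigma$ has a maximal singularity, then
there is a birational map $\psi\colon V\dashrightarrow V'$ such that
$\psi_*\Sigma\subset|-n'K_{V'}|$ with $n'<n$.}

This implies Theorem 0.2, and hence Theorem 0.1. Indeed, given a
birational map from $X$ to a Mori fibre space, let $\Sigma$ be the
transform of a very ample complete linear system. After finitely many
applications of Theorem 1.1 there is no maximal singularity, and then
the map is an isomorphism by the Noether-Fano criterion \cite{Co}.

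By \cite{Co}, a maximal singularity $E$ can be chosen to be the
exceptional divisor of an extremal extraction $V^+\to V$ that starts a
Sarkisov link. Then $-K_{V^+}$ lies in the interior of the movable cone
(see \cite[\S 2]{AK}). So a sequence of inverse flips, possibly empty,
leads from $V^+$ to a terminal $\QQ$-factorial three-fold $W$ as in
Theorem 0.3. We call $W$ the {\it midpoint}. The number
$$
P_k=h^0(-kK_W)
$$
is the dimension of the space of sections of $kH$ that have order
$\geqslant ka$ along $E$.\vspace{0.3cm}

{\bf 1.4. The list of extractions.} We have to consider the following:

(a) the extraction of a curve $\Gamma$ that avoids $o_1,o_2$; here
$a=1$, and $\deg\Gamma<H^3$ because
$\nu^2\deg\Gamma\leqslant n^2H^3$;

(b) the blow-up of $o_1$ or $o_2$;

(c) a blow-up of $o$ with weights $(2,1,1,1)$ as in Subsection 1.2;

(d) the ordinary blow-up of an $A_k$ point;

(e) a blow-up of a smooth point with weights $(1,b,c)$, where
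$b\leqslant c$ are coprime and $a=b+c$;

(f) a blow-up with weights $(r,2a-r,a,1)$, where $r<a$ are coprime and
the local equation has weight $2a$; the centre is an $A_k$ point, or
else it is $o$ and $(r,a)=(2,3)$;

(g) a blow-up of the point $xy+z^2+w^3=0$ with weights $(1,5,3,2)$;
here $a=4$.

For centres containing $o_i$ this is Kawamata's theorem \cite{Ka}. For
smooth points and $A_k$ points it is due to Kawakita \cite{K1}. In type
(2), by \cite{K2,Ya}, an extraction at $o$ is either the one in (f) or
has weights $(r_1,r_2,a,1)$, with $\phi$ of weight $r_1+r_2=3a$. Since
$\phi$ is simple, the latter forces $a=1$.

In type (3) we first test the divisor $E_0$ of (c). If it is maximal,
we take $E=E_0$. Suppose that $m={\rm ord}_{E_0}\Sigma\leqslant n$. The
surface $E_0$ is a cone over a smooth cubic with vertex the point
$\frac12(1,1,1)$, and the transform of $\Sigma$ has degree $m/2$ on its
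rulings. So this transform has multiplicity $\leqslant n/2$ at the
vertex and along each curve of $E_0$ that avoids the vertex. By
\cite{Ka}, a maximal singularity over $o$ is then centred at a smooth
point of $X^+$, whence $a\geqslant3$.

By \cite{K2,Ya}, the extractions of discrepancy $\geqslant3$ at a $cD$
point are the one in (f) and three series, with weights $(r+1,r,a,1)$,
$(r+1,r,a,1,r+2)$ and $(\frac{r+1}2,\frac{r-1}2,4,1,r)$. In these
series the equation in the first four coordinates contains no monomial
$x_4^2x_i$, for reasons of weight. Its cubic term is therefore singular
on the $x_4$-axis, which is not the case at $o$. So the list is
complete.


\section{The technique of counting moduli}

In this section we prove Theorem 0.3 and use it to bound the numbers
$P_k$ from below.\vspace{0.3cm}

{\bf 2.1. Proof of Theorem 0.3.} Let $\iota\colon U\subset W$ be the
smooth locus. Since the singularities are isolated and Cohen-Macaulay,
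${\rm Ext}^1(\Omega_W,\OO_W)=H^1(U,T_U)$, and $R^1\iota_*T_U$ is the
sheaf of local first order deformations. Denote its length by $\theta$.

{\bf Lemma 2.1.} {\it For every projective terminal three-fold,}
\begin{equation}\label{RR}
\theta-\chi(T_W)=22\chi(\OO_W)-\tfrac12\tilde e(W)-\delta(W)-\chi(-K_W).
\end{equation}

{\bf Proof.} Suppose first that $W$ has only quotient singularities.
Then $\theta=0$ and $\chi(\Omega^{[2]}_W)=\frac12e(W)-\chi(\OO_W)$.
Apply the orbifold Riemann-Roch theorem \cite{Kw} to the virtual bundle
$T-\Omega^2-\OO(-K)+21\,\OO$. Its term in the Chern numbers vanishes
identically. Put $D=(1-\zeta)(1-\zeta^{-1})$. A point
$\frac1r(1,-1,b)$ contributes
$$
\frac1r\sum_{\zeta^r=1,\ \zeta\neq1}
\frac{(2-D)(1-\zeta^{-b})+20}{D(1-\zeta^{-b})}
=\frac1r\Bigl(\sum\frac{12}D-(r-1)\Bigr)=r-1 .
$$
Here we paired $\zeta$ with $\zeta^{-1}$ and used
$\sum D^{-1}=(r^2-1)/12$. This gives (\ref{RR}).

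In general we argue as in Reid's proof of the plurigenus formula
\cite[\S 10]{Re}. Comparison with a resolution shows that the
difference of the two sides is a sum of terms, each depending only on
the germ of a singular point. Both sides are constant in projective
$\QQ$-Gorenstein families. For the left side this holds because it is
minus the Euler characteristic of the tangent complex of the index one
covering stack, a local complete intersection. The $\QQ$-smoothing of a
germ is realized in a projective family with no other singularities:
take an equivariant projective closure of the deformed index one cover,
pass to the quotient and resolve away from the given point. So the term
of a germ equals that of its basket, which is zero. Q.E.D. for the
lemma.

Let $\overline W$ be the anticanonical model. Choose a resolution
$f\colon\widehat W\to W$ which is an isomorphism over the smooth locus
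of $\overline W$, such that the exceptional locus over $\overline W$ is
a simple normal crossing divisor $\Delta$ supporting an effective
relatively anti-ample divisor $\Delta'$. Put $L=-f^*K_W$ and
$$
{\cal G}=\Omega^2_{\widehat W}(\log\Delta)(\lceil L\rceil-\Delta).
$$
If $A$ is an ample $\QQ$-divisor with fractional part supported on
$\Delta$, then $H^i(\Omega^j(\log\Delta)(-\lceil A\rceil))=0$ for
$i+j<3$ \cite{AMPW}. Taking $A=L-\varepsilon\Delta'$ and dualizing, we
get $H^2({\cal G})=0$.

Over $U$ the image of $\Delta$ has dimension $\leqslant1$, so its Du
Bois complex of 2-forms is zero. Therefore
$Rf_*\Omega^2(\log\Delta)(-\Delta)=\Omega^2_U$ over $U$. Thus
$Rf_*{\cal G}|_U=T_U$, and we obtain a morphism
$Rf_*{\cal G}\to R\iota_*T_U$. As $H^2({\cal G})=0$, the Leray
differential
$$
H^0(R^1f_*{\cal G})\to H^2(f_*{\cal G})=H^2(T_W)
$$
is surjective. It factors through the differential
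$H^0(R^1\iota_*T_U)\to H^2(T_W)$, which is then surjective too. Hence
$$
h^1(U,T_U)-h^0(T_W)=h^1(T_W)+\theta-h^2(T_W)-h^0(T_W)
\leqslant\theta-\chi(T_W).
$$
By Kawamata-Viehweg vanishing, $\chi(\OO_W)=1$ and
$\chi(-K_W)=h^0(-K_W)$. Q.E.D. for Theorem 0.3.\vspace{0.3cm}

{\bf 2.2. The main inequality.} Set $h=1+\rho-\frac12\tilde e$, where
$\rho$ is the Picard number. This is an integer by (\ref{RR}). We have
$h(X)=30$ and $h(Y)=27$. For the latter it suffices to consider a
quartic with a single $D_4$ point. Then $e(X)=-52$ and the exceptional
divisor of $X^+$ has $e=5$, so $e(X^+)=-48$ and $e(Y)=-50$.

{\bf Proposition 2.1.} {\it Outside a negligible set, every midpoint
satisfies $d(W)\geqslant38$.}

{\bf Proof.} Terminal weak Fano three-folds are bounded \cite{Bi}. By
noetherian induction it suffices to treat a family $W_t$ over an
irreducible base in which the midpoints with $d\leqslant37$ are dense.
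We may shrink the base and pass to finite covers. Then $d(W_t)$ is
constant. The geometric generic fibre is $\QQ$-factorial with $\rho=2$,
since the rank of the class group does not drop under specialization.
Its two-ray game spreads out over the base, and so does the link from
$Y$ to $X$.

We obtain a family of quartics $X_t$ such that $W_t$ determines $X_t$
up to finitely many choices, and
$\dim{\rm Aut}\,W_t\leqslant\dim{\rm Aut}\,X_t$. The number of moduli
of the $X_t$ is at most the generic rank of the Kodaira-Spencer map of
the $W_t$. By Theorem 0.3, the quartics projectively equivalent to some
$X_t$ form a set of dimension $\leqslant37+24=61$. Q.E.D.

{\bf Lemma 2.2.} {\it If $W_1\dashrightarrow W_2$ is a terminal flip,
then $\tilde e(W_2)\leqslant\tilde e(W_1)$.}

{\bf Proof.} Work over a small neighbourhood of the image of the
flipping curves. The local $\QQ$-smoothings extend to a deformation
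$W_{1,t}$, and the contraction and the flip deform with it
\cite[11.4, 11.7]{KM}. So $W_{1,t}$ and $W_{2,t}$ are small projective
modifications of one three-fold with rational singularities, and their
fibres are trees of rational curves. The number of curves in a fibre is
at most the rank of the local analytic class group of its image.
Equality holds for $W_{1,t}$, because quotient singularities are
analytically $\QQ$-factorial. Thus
$\tilde e(W_2)\leqslant e(W_{2,t})\leqslant e(W_{1,t})=\tilde e(W_1)$.
Q.E.D.

So $h(W)\leqslant h(V^+)$. Since $d(W)=h(W)+19-\delta(W)-P_1$, we get
\begin{equation}\label{main}
\delta(W)+P_1\leqslant h(V^+)-19 .
\end{equation}

{\bf Proposition 2.2.} {\it Assume that $P_1\leqslant2$, and put
$h=h(V^+)$.

{\rm (i)} We have $h\geqslant26$. If $h\leqslant28$, then $P_1=2$ and
$P_3\geqslant5$. If $h\leqslant27$, then $P_2\geqslant4$.

{\rm (ii)} If $P_1\leqslant1$ and $h\leqslant30$, then $h\geqslant29$
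and $P_2\geqslant2$.

{\rm (iii)} If $h=26$, or if $P_1\leqslant1$ and $h=29$, then $V^+$ has
no quotient point of index $\geqslant4$.}

{\bf Proof.} Write $\delta=\delta(W)$ and $\sigma=\sigma(W)$. Reid's
Riemann-Roch formula gives (see \cite{Re,CC})
$$
0<(-K_W)^3=2P_1-6+\sigma-\sum\frac{b_i^2}{r_i},\qquad
P_2=5P_1-10+\sigma .
$$
By the Cauchy-Schwarz inequality
$\sum b_i^2/r_i\geqslant\sigma^2/(\sigma+\delta)$, so
$$
\frac{\sigma\delta}{\sigma+\delta}>6-2P_1 .
$$
As $\sigma\leqslant\delta$, we get $\delta\geqslant13,9,5$ for
$P_1=0,1,2$ respectively. For $P_1=1$, the bound $\delta\leqslant10$
gives $\sigma\geqslant7$, and $\delta=9$ gives $\sigma\geqslant8$. For
$P_1=2$, the bound $\delta\leqslant6$ gives $\sigma\geqslant4$, and
$\delta=7$ gives $\sigma\geqslant3$.

If $P_1=2$ and $\sigma\geqslant4$, then $P_3>P_2\geqslant4$. If
$P_1=2$, $\sigma=3$ and $\delta=7$, then $\sum b_i^2/r_i<1$ forces the
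indices to be $3,3,4$, and Riemann-Roch gives $P_3=5$. With
(\ref{main}) this proves (i) and (ii).

In (iii) we have $\delta-\sigma\leqslant1$, so all points of $W$ have
index $\leqslant3$. Thus all discrepancies of $W$ are
$\geqslant\frac13$, and flips do not decrease them. Q.E.D.
\vspace{0.3cm}

{\bf 2.3. The number $h(V^+)$.} For a smooth curve $\Gamma\subset V$
avoiding $o_1,o_2$, let $j=j(\Gamma)$ be the number of common zeros on
$\Gamma$, with multiplicities, of the maximal minors of the Jacobian
matrix of $V$.

{\bf Proposition 2.3.} {\it The difference $h(V)-h(V^+)$ equals $0$,
$a$ and $1$ in the cases {\rm (e)}, {\rm (f)} and {\rm (g)}
respectively. For the extraction of a smooth rational curve it is at
least $\min(j,3)$.}

{\bf Proof.} In the case (e) we have $e(E)=3$. In the case (f) we
deform the local equation, keeping its weight, until its leading term
is equivalent to $xy+z^2+w^{2a}$. The weighted blow-ups form a
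$\QQ$-Gorenstein family, so $\tilde e(V^+)-\tilde e(V)$ does not
change. Now the centre has $\mu=2a-1$, the blow-up has only quotient
points on $E$, and $e(E)=4$. So $\tilde e$ increases by $2a+2$. In the
case (g) we have $\mu=2$ and $e(E)=3$, so $\tilde e$ increases by 4.

For a curve, work over small neighbourhoods of the singular points of
$V$ on $\Gamma$. As in Lemma 2.2, choose a $\QQ$-smoothing $V^+_t$; it
induces a deformation $V^+_t\to V_t$ of the extraction. The sheaves
$\OO(-kE)$, $k\geqslant0$, have no higher direct images, so the
symbolic powers $I^{(k)}$ of the ideal of $\Gamma$ deform flatly. Hence
$V_t^+\to V_t$ is the extraction of a smooth disc $\Gamma_t$, and the
sheaves $I/I^{(2)}$ form a family of vector bundles. The differential
of the local equation of $V_t$ is a section of the kernel of the map
from the ambient conormal bundle onto $I/I^{(2)}$. So the number $j$ of
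its zeros is preserved.

Let $q\in\Gamma_t$, and let $\rho_q$ be the rank of the analytic class
group of $V_t$ at $q$. Since $V^+_t$ is analytically $\QQ$-factorial,
the fibre over $q$ has $1+\rho_q$ components. Comparing Euler
characteristics, we get
$$
2\bigl(h(V)-h(V^+)\bigr)=\sum_q(\mu_q+\rho_q).
$$
At an $A_k$ point, $\mu_q+\rho_q=2\lceil k/2\rceil$, and the equation
$xy+z^2+w^{k+1}=0$ shows that $q$ contributes at most
$\lceil k/2\rceil$ to $j$. At any other singular point
$\mu_q+\rho_q\geqslant5$: for $D_4$ the sum is 6, and otherwise
$\mu_q\geqslant5$. Q.E.D.


\section{Untwisting}

In this section we prove Theorem 1.1 for the extractions (b), (c), (d)
and for the lines on $X$.\vspace{0.3cm}

{\bf 3.1. Two observations.} Suppose that $E$ is the only divisor on
$V'$ contracted by the inverse of a birational map
$\psi\colon V\dashrightarrow V'$. On $V^+$ the system $\Sigma$ has
class $-nK-(\nu-na)E$. Pushing this forward to $V'$ gives $n'<n$. We
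say that $\psi$ {\it untwists} $E$. Proposition 1.2 thus settles (b)
and (c).

{\bf Lemma 3.1.} {\it If $-K_{V^+}$ is the pull back of $\OO(1)$ under
a morphism of degree $2$ onto a weighted projective space, then the
Galois involution $\tau$ untwists $E$.}

{\bf Proof.} Here $V^+=W$, so the morphism contracts no divisor and
$\tau$ is an isomorphism in codimension 1 on $V^+$. The divisor
$E+\tau E$ is proportional to $K$, hence $\tau E\neq E$. Q.E.D.

Applied to the projection from a double point, this settles (d) on
$X$.\vspace{0.3cm}

{\bf 3.2. Lines on the quartic.} Let the centre of $E$ be the line
$L=\{u=0\}$, where $u=(x_1,x_2,x_3)$, and let $s,t$ be the other two
coordinates. Write $F=F_1+\dots+F_4$ with $F_k$ of degree $k$ in $u$.
Then $F_1=J(s,t)\,\xi$, where $\deg J=j$ and $\xi$ is a non-zero linear
form in $u$ at each point of $L$.

Call a zero of $J$ {\it special} if at this point the form $\xi$
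divides the quadratic form $F_2$. A special zero is a singularity of
rank $\leqslant2$, so it is the point $o$. Lines with $j=2$ and $j=3$
occur in codimension 3 and 5 respectively, and a special zero imposes
three more conditions. So we may assume that
\begin{equation}\label{special}
\mbox{no line with $j=3$ has a special zero.}
\end{equation}

If $j=0$, the cubic residual to $L$ in a general plane meets $L$ in
three smooth points of $X$, whence $\nu\leqslant n$. If $j=3$, we may
take $\xi=x_1$. A general plane through $L$ in the hyperplane $x_1=0$
cuts out $2L$ and a conic. By (\ref{special}) this conic meets $L$ at
smooth points of $X$, and again $\nu\leqslant n$. So $j\in\{1,2\}$.

Let $j=1$. In suitable coordinates near the zero of $J$,
$$
X=\{xy+\phi(z,w)=0\},\quad L=\{y=z=w=0\},\quad
k={\rm mult}\,\phi\in\{2,3\},
$$
and $V^+$ is the blow-up with weights $(0,k,1,1)$. On $V^+$ the net of
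hyperplanes through $L$ is anticanonical. Its only base point is a
quotient point $\frac1k(1,1,-1)$, where it is generated by
$z',w',\epsilon^{k-1}$ in orbifold coordinates $z',w',\epsilon$. After
$k-1$ Kawamata blow-ups the net is free and still anticanonical. We get
a relatively minimal elliptic fibration over $\PP^2$, and the last
exceptional divisor is a section.

The reflection $\tau$ in this section is an isomorphism in codimension
1. For $k=3$ the exceptional divisor of the first Kawamata blow-up lies
over a line. It consists of the fibre components that meet the section,
so $\tau$ preserves it. Hence $\tau$ is an isomorphism in codimension 1
on $V^+$. If $\tau E=E$, then $\tau$ is a projective involution of $X$,
and quartics with such an involution have codimension 16. So $\tau$
untwists $E$.

Let $j=2$. We may take $\xi=x_1s+x_2t$, and $(u,\xi)$ is a rational map
of degree 2 onto $\PP(1,1,1,2)$. Suppose that there is no special zero.
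Give the local coordinate $\xi$ weight 2, and the other two coordinates
normal to $L$ weight 1. The leading term $J\xi+F_2|_{\xi=0}$ of $F$ is
then irreducible over every point of $L$. So this weighted blow-up is
$V^+$, the map $(u,\xi)$ is regular on it, and Lemma 3.1 applies.
\vspace{0.3cm}

{\bf 3.3. A line with a special zero.} Let $j=2$, with a special zero
at $t=0$. Thus $J=t(J_1s+J_2t)$, and we may take $s=x_0$, $\ell_1=x_1$.
The term of $F_2$ containing $s^2$ is divisible by $sx_1=\xi-x_2t$, so
$$
F=stB_1+t^2B_2+sC_1+tC_2+F_4 ,
$$
where $B_i=J_i\xi+b_i(u)$ and $C_i$ are forms in $(u,\xi)$ of weighted
degrees 2 and 3. Put $\zeta=sB_1+tB_2$ and
$$
M=\begin{pmatrix}x_1&x_2&-\xi\\ B_1&B_2&-\zeta\\
C_1&C_2+\zeta&F_4\end{pmatrix},\qquad A=x_1B_2-x_2B_1 .
$$
The equations $M(s,t,1)^{\rm T}=0$ define $X$. After elimination of
$\zeta$, the transposed equations $(p,t',1)M=0$ become
$$
x_1p+t'B_1+C_1=0,\qquad (\xi-x_2t')p=t'^2B_2+t'C_2+F_4 .
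$$
These are the equations (\ref{Y}) of $Y$, with $t'$ in place of $t$,
with $y_1=\xi-x_2t'$, and with $y_2-p$ a form in $u,t',y_1$. By
Cramer's rule, the open subsets $A\neq0$ of $X$ and of $Y$ are both
isomorphic to $\{\det M=0,\ A\neq0\}\subset\PP(1,1,1,2,3)$. This
defines $\psi\colon X\dashrightarrow Y$. The functions $t$ and $t'$ are
the two roots of
$$
x_1F=At^2+Bt+C,\qquad B=\xi B_1-x_2C_1+x_1C_2,\quad C=\xi C_1+x_1F_4 .
$$

The present family has codimension 6. The reducibility of $A$ and the
relation $A\mid B$ each impose at least three more conditions, so we
exclude both. Then $D=\{A=0\}\subset X$ is a prime divisor, as $X$ is
factorial. Its complement has no non-constant units, so
$D'=\{A=0\}\subset Y$ is irreducible too. Both divisors map
birationally onto the surface $A=0$ in $\PP(1,1,1,2)$.

Since $t+t'=-B/A$, the coordinate $t$ has a simple pole along $D'$,
and $s/t=-x_2/x_1$ there. So $\psi^{-1}$ maps $D'$ onto $L$. Along $D$
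the coordinate $t'$ has a simple pole and $p$ has at most a simple
pole. So $\psi$ maps $D$ to a Gorenstein point of $Y$ at which $u=0$.
The 3-forms on $X$ and $Y$ with divisor $-\{x_1=0\}$ are proportional,
again because there are no units. Hence both discrepancies equal 1. We
have proved the following.

{\bf Proposition 3.1.} {\it The map $\psi$ untwists $L$. Its inverse
untwists the ordinary blow-up of a singular point of $Y$ lying over the
point $u=0$ of $\PP^3$.}\vspace{0.3cm}

{\bf 3.4. Double points of $Y$.} Let $V^+$ be the ordinary blow-up of
an $A_k$ point $q\in Y$. Choose coordinates $(u,t)$ on $\PP^3$ with
$\pi(q)=\{u=0\}$. Let $\alpha,\beta$ be the linear parts of $q_3,q_4$
at $\pi(q)$, in the chart $t=1$.

Suppose first that $q_4(q)\neq0$ or $\ell_1\ell_2(q)\neq0$. Then one of
the equations (\ref{Y}) has both $y$-derivatives non-zero at $q$. Its
linear part at $q$ gives a section $G$ of $2H$ which is singular at $q$
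and does not vanish at $o_1,o_2$. On the line $u=G=0$ the cubic
equation vanishes identically, and $y_1y_2-q_4$ has a double root at
$q$. So $u=G=0$ cuts out on $Y$ a scheme of length 2 supported at $q$,
and $(u,G)$ is a morphism $V^+\to\PP(1,1,1,2)$. Its degree is 2,
because $(-K_{V^+})^3=1$. Lemma 3.1 applies.

Otherwise, since the differentials of the two equations are dependent
at $q$, we may assume that $\ell_1=y_1=q_3=q_4=0$ at $q$. Put
$\eta=y_2(q)$ and $J_1=\ell_2(q)$. The line $L=\{u=0\}$ lies on $X$,
and for this line
\begin{equation}\label{F1}
F_1=t(J_1s^2\ell_1+st\alpha+t^2\beta).
\end{equation}
If $(\eta,J_1)\neq(0,0)$, the singularity of $q$ means that
$\eta^2\ell_1+\eta\alpha+J_1\beta=0$. So $j(L)\geqslant2$ and $o$ is a
special zero. By (\ref{special}), $j(L)=2$, and consequently $q$ is the
only Gorenstein singularity over $\pi(q)$. Proposition 3.1 applies.

If $\eta=J_1=0$, then $q$ is a cross point and $X$ is general in the
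family of codimension 7 of Subsection 1.2. Over a general line through
$\pi(q)$ in the plane $\alpha=0$, the curve residual to the two
half-lines has degree 2 and a double point at $q$. These curves sweep
out a surface, so $2n\geqslant2\nu$ and $E$ is not maximal.


\section{Exclusion of curves}

In this section we show that in the case (a) the centre $\Gamma$ must
be a line on $X$.\vspace{0.3cm}

{\bf 4.1. Residual curves.} Suppose that $\Gamma$ lies in the base
locus of a pencil in $|H|$. A general member $S$ of the pencil is
normal, because $V$ has isolated singularities. We use Mumford's
intersection numbers on $S$.

{\bf Lemma 4.1.} {\it Let the base curve be $\Gamma+\Gamma'$, where
$\Gamma\not\subset\Gamma'$. If $(\Gamma\cdot C)\geqslant\deg C$ for
every component $C$ of $\Gamma'$, then $\nu\leqslant n$.}

{\bf Proof.} We have $(\Gamma'\cdot C)\leqslant0$ for all $C$, so
$\Gamma'$ is not big. On the other hand,
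$\nu\Gamma'\sim(\nu-n)H+(nH-\nu\Gamma)$, and the last class is
effective. Q.E.D.

We write $N^*$ for the conormal bundle of a smooth curve $\Gamma$ in
the ambient space. A form $G$ of degree $k$ vanishing on $\Gamma$ has a
differential $dG\in H^0(N^*(k))$. It has order $\geqslant2$ along $E$
precisely when $dG$ lies, at a general point, in the span of the
differentials of the equations of $V$.\vspace{0.3cm}

{\bf 4.2. Cubic curves on $X$.} Let $\Gamma$ be a twisted cubic. Then
$P_1=1$, and Propositions 2.2(ii) and 2.3 give $j\leqslant1$ and
$P_2\geqslant2$. A quadric $G$ of order $\geqslant2$ satisfies
$dG=\lambda\,dF$, where $\lambda$ is a section of a line bundle of
degree $j-6<0$. So $G$ is singular along $\Gamma$, and it is the square
of the hyperplane containing $\Gamma$. Thus $P_2=1$, a contradiction.

Let $\Gamma$ be a plane cubic, so that $\Gamma'=L$ is a line. If
$j(L)\leqslant2$, the pencil $|H-L|$ on $S$ has a moving point on $L$,
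whence $(\Gamma\cdot L)\geqslant1$. If $j(L)=3$, then by Subsection 3.2
we have $H\sim2L+C$ on $S$ with $(C\cdot L)\geqslant2$. Then $L^2<0$,
and again $(\Gamma\cdot L)\geqslant1$. Lemma 4.1 excludes both cases.
\vspace{0.3cm}

{\bf 4.3. Conics on $X$.} Let $\Gamma=\{g=z=w=0\}$ and
$F=gg'+zh_1+wh_2$. The surface $S$ is $gg'+zh=0$, where
$h=h_1+\lambda h_2$.

Suppose that the plane section is $2\Gamma$. This is a condition of
codimension 3, and $j$ common zeros of $h_1,h_2$ on $\Gamma$ impose $j$
more conditions. So $j\leqslant4$, and $S$ has at least two nodes on
$\Gamma$ at smooth points of $X$. Blow up two of them, with exceptional
curves $R_1,R_2$. Then $H=2\Gamma+R_1+R_2$, so $\Gamma^2=0$ and
$\Gamma$ is nef. But $\Gamma$ has negative intersection with the
effective class $nH-\nu R_1-\nu R_2$. Hence $\Gamma'\neq\Gamma$.

Let $j\leqslant1$, and let $C$ be a component of $\Gamma'$. At smooth
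points of $X$, the local intersection numbers of $\Gamma$ and $C$ on
$S$ and in the plane agree. At the singular point, if there is one, the
loss is at most 1. This is clear for a transversal intersection. If the
curves are tangent, then $h|_C$ has a simple zero, and we use
${\rm div}\,g-\Gamma\leqslant{\rm div}\,h$. So
$(\Gamma\cdot C)\geqslant2\deg C-1$, and Lemma 4.1 applies.

Let $j\geqslant2$. By Propositions 2.2(i) and 2.3, either
$P_2\geqslant4$, or $j=2$ and $P_3\geqslant5$.

In the first case there is a quadric $G\notin{\mathbb C}[z,w]$ with
$dG$ proportional to $dF$ along $\Gamma$. It does not contain the
plane, since $\Gamma'\neq\Gamma$. So $dG$ has no zeros on $\Gamma$, and
$$
F=GG'+z^2r_1+zwr_2+w^2r_3
$$
with quadrics $G',r_i$. Such forms depend on at most $6+23+35=64$
parameters, so they have codimension $\geqslant6$. A common zero of
$G',r_1,r_2,r_3$ on $\Gamma$ imposes three more conditions, and we
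exclude it. The curves of degree 4
$$
w=\lambda z,\qquad G=\kappa z^2,\qquad
\kappa G'+r_1+\lambda r_2+\lambda^2r_3=0
$$
cover $X$, and a general one meets $\Gamma$ in a scheme of length 4 in
the smooth locus of $X$. Hence $4n\geqslant4\nu$, a contradiction.

In the second case there is a cubic $C\notin{\mathbb C}[z,w]$ of order
$\geqslant3$. Write $dF=\ell\xi$, where $\ell$ is a linear form and
$\xi\in H^0(N^*(3))$ has no zeros. If a form in $I_\Gamma^2$ has order
$\geqslant3$ along $E$, then its class in ${\rm Sym}^2N^*$ is divisible
by $\xi$. As $H^0(N^*)=0$, the equality $dC=0$ would give
$C\in I_\Gamma^3$, that is, $C\in{\mathbb C}[z,w]$. So we may assume
that $dC=\xi$, and then $F-\ell C\in I^2_\Gamma$. Since $H^0(N^*(1))$
is spanned by $z,w$, we can change $\ell$ by a combination of $z,w$ so
that
$$
F-\ell C\in g(z,w)^2+(z,w)^3 .
$$
Now the line $\ell=z=w=0$ has $j=3$ and has a special zero where $g=0$.
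This contradicts (\ref{special}).\vspace{0.3cm}

{\bf 4.4. Curves of degree 1 on $Y$.} In suitable coordinates
$\Gamma=\{x_3=x_4=y_1'=y_2'=0\}$, where $y'_i-y_i$ is a quadric in the
$x$'s. Here $P_1=2$, so Propositions 2.2(i) and 2.3 give $j\leqslant1$
and a section $G\notin{\mathbb C}[x_3,x_4]$ of $2H$ of order
$\geqslant2$. Let $\Phi_3,\Phi_4$ be the equations (\ref{Y}). Then
$$
0\neq dG=\lambda_3\,d\Phi_3+\lambda_4\,d\Phi_4 ,
$$
where $\lambda_3,\lambda_4$ are rational sections of $\OO_\Gamma(-1)$
and $\OO_\Gamma(-2)$ with at most $j$ poles. So $j=1$ and
$\lambda_4=0$, and we may write
$$
\Phi_3=x_1G+x_3R_3+x_4R_4,\qquad R_3,R_4\in I_\Gamma .
$$
The only singular point $q$ of $Y$ on $\Gamma$ is $x_1=0$. In
particular, $X$ is of type (2).

The forms $\ell_1,\ell_2$ are independent. They do not span
$\langle x_3,x_4\rangle$, since $q_3\notin(\ell_1,\ell_2)$. Therefore,
for general $\lambda,\kappa$ the equations
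$$
x_4=\lambda x_3,\qquad G=\kappa x_3^2,\qquad
\kappa x_1x_3+R_3+\lambda R_4=0
$$
can be solved for $y_1,y_2$. They define a plane $\PP^2\supset\Gamma$
inside $\{\Phi_3=0\}$, on which $\Phi_4$ cuts out $\Gamma$ and a cubic
curve $C$. These cubics cover $Y$.

If $q\in C$, then the tangent plane at $q$ to this $\PP^2$ lies in the
tangent cone of $Y$. That cone has rank $\geqslant3$, and
$T_q\Gamma$ is not in its vertex because $j=1$. So it contains at most
two planes through $T_q\Gamma$. Hence a general $C$ meets $\Gamma$ only
at smooth points of $Y$, and $3n\geqslant3\nu$, a contradiction.
\vspace{0.3cm}

{\bf 4.5. Curves of degree 2 on $Y$.} If $\pi(\Gamma)$ is a conic, then
$\Gamma$ is smooth and rational, $P_1=1$ and $h(V^+)\leqslant27$. This
contradicts Proposition 2.2(i). So $\Gamma$ is a double cover of a line
$\Lambda$, and $S$ is the preimage of a general plane through
$\Lambda$. The curve $\Gamma'$ has degree 1 and is a disjoint union of
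fibres $K$ of $\pi$: either one conic or two half-lines.

The lines through $\pi(K)$ cut out on $S$ the curve $K$ and a residual
pencil. In the notation of Subsection 3.4, the residual curve in the
direction $v$ meets $K$ at the zeros of
$$
y_2^2\ell_1(v)+y_2\alpha(v)+J_1\beta(v)\qquad\mbox{or}\qquad
y_2\ell_1(v)+y_1\ell_2(v)+\alpha(v),
$$
according as $K$ is a half-line $y_1=0$ or a conic. For the direction
of $\Lambda$ this function vanishes on no component of $K$. As $v$ runs
over all directions in $\PP^3$, these functions span a space of
dimension $\geqslant2$. For a half-line this follows from (\ref{F1})
and (\ref{special}). For a conic it follows from the independence of
$\ell_1,\ell_2$ in type (2), and of $\ell_1,\alpha$ in type (3).

If the residual pencil has a moving point on a component $C$ of $K$,
then $(\Gamma\cdot C)=((H-K)\cdot C)\geqslant1$. This can fail only
when $K$ is a reducible conic and all the functions vanish at a point
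$q\in\Gamma\cap C$. Then $\Phi_3$ is singular at $q$, so $q$ is not the
cross point. The base curve of the pencil has an ordinary node at $q$,
and $q\in Y$ has rank $\geqslant3$. Hence $q$ is a node of $S$, and
$(\Gamma\cdot C)\geqslant\frac12=\deg C$. In all cases Lemma 4.1
excludes $\Gamma$.


\section{Exclusion of points}

In this section we exclude the extractions (e), (f) and (g), which
completes the proof of Theorem 1.1.\vspace{0.3cm}

{\bf 5.1. Smooth points.} On $X$ they are excluded by the
$4n^2$-inequality, since the self-intersection of $\Sigma$ has degree
$4n^2$; see \cite{IM} and \cite[Subsection 2.1]{P24}.

Let the centre be a smooth point $p\in Y$. A divisor of order
$\geqslant b+c$ along $E$ is singular at $p$. The fibres of $\pi$ lie
in planes, so at most two independent linear forms are singular at $p$,
with equality only at a cross point. As $h(V^+)=27$, Proposition 2.2(i)
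shows that $p$ is a cross point, that the linear parts $\alpha,\beta$
of $q_3,q_4$ have order $\geqslant b+c$, and that $P_2\geqslant4$.

Let $x$ be a third linear form vanishing at $p$. In the local
coordinates $x,y_1,y_2$,
$$
\beta=y_1y_2+\gamma x^2+\dots,\qquad
\alpha=-x(\lambda_1y_2+\lambda_2y_1)+\gamma'x^2+\dots,
$$
where $\ell_i\equiv\lambda_ix$ modulo $\alpha,\beta$. If $b<c$, both
quadratic terms are divisible by the coordinate of weight $c$. This
forces $\gamma=\gamma'=\lambda_1\lambda_2=0$, which does not happen in
type (3) and has codimension $5+3$ in type (2).

So $b=c=1$, and some section of $2H$ outside
${\mathbb C}[\alpha,\beta]$ has multiplicity $\geqslant4$ at $p$.
Modulo quadratic forms in $\alpha,\beta$, it has the form
$$
k_0x^2+k_1\alpha+k_2\beta+x(k_3\alpha+k_4\beta).
$$
If $(\lambda_1,\lambda_2)\neq(0,0)$, the quadratic terms give
$k_0=k_1=k_2=0$, and the cubic terms give $k_3=k_4=0$. The case
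$\lambda_1=\lambda_2=0$ has codimension 7, so there $\gamma'\neq0$ and
$\ell_1,\ell_2$ span $\langle\alpha,\beta\rangle$. Again $k_2=0$. Now
$\alpha$ contains $y_1^2y_2$ or $y_1y_2^2$, so $k_1=0$, and then the
other $k_i$ vanish. This contradiction excludes (e).\vspace{0.3cm}

{\bf 5.2. Singular points: a reduction.} In the cases (f) and (g) the
functions of order $\geqslant a$ span a subspace of dimension 2 and 1,
respectively, in the cotangent space of the centre. The linear forms
vanishing at the centre inject into this space, except at a cross point
of $Y$. A singular cross point is a node and admits no such extraction.
So $P_1\leqslant2$ in the case (f) and $P_1\leqslant1$ in the case (g).

In the case (g) we have $h(V^+)\in\{26,29\}$, and $V^+$ has a quotient
point of index 5. This contradicts Proposition 2.2(iii). In the case
(f) we have $h(V)-a\geqslant26$, so $V=X$ and $a\leqslant4$. If $a=4$,
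there is a quotient point of index $8-r\geqslant5$, which is again
impossible.

Thus $a\in\{2,3\}$ and $P_1=2$. Let $y,z$ be the linear forms of order
$\geqslant a$, and let $\Pi=\{y=z=0\}$. We work in an affine chart with
the centre at the origin. A function has order $\geqslant k$ along $E$
if and only if it is congruent modulo $F$ to a function of weight
$\geqslant k$.\vspace{0.3cm}

{\bf 5.3. Discrepancy 3.} Let $x',y',z',w'$ be analytic coordinates of
weights $r,6-r,3,1$, where $r\in\{1,2\}$. We may assume that $z'=z$ and
that $y'$ has linear part $y$. Since $P_2\geqslant4$, there is a
polynomial $G$ of degree $\leqslant2$ and weight $\geqslant6$ which is
not a quadratic form in $y,z$.

On $\Pi$ the function $y'$ has weight $\geqslant3$ in $x',w'$. So
$G|_\Pi$ has weight $\geqslant r+3>2r$, and therefore vanishes. Thus we
may take $G=yl_1+zl_2$, where $l_1,l_2$ are affine functions of two
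linear coordinates complementary to $y,z$. A non-zero function of this
kind has weight $\leqslant r$, so $l_1\neq0$. Restricting to $z=0$, we
see that there $l_1$ has weight $r$ and $y$ has weight $6-r$. If $r=1$,
then $F|_\Pi$ has multiplicity $\geqslant6$. So $\Pi\subset X$,
contrary to factoriality.

Hence $r=2$, and the weights $(2,4,3,1)$ are attained by linear
coordinates $x=l_1,y,z,w$. Exactly 17 monomials of degree $\leqslant4$
have weight $<6$, and flags in $\PP^4$ depend on 10 parameters. So $X$
belongs to an irreducible family of codimension $\geqslant7$, and we
may assume that $F$ contains $zw^3$. Then the plane
$y=x-\lambda z=0$ cuts out the line $L=\{x=y=z=0\}$ with multiplicity
one, together with a moving cubic $C$. On $V^+$ we have $E^3=\frac14$
and $(E\cdot L)=1$, and $nH-\nu E$ is positive on curves in $E$.
Therefore
$$
0\leqslant((nH-\nu E)\cdot C)\leqslant(nH-\nu E)(H-4E)(H-2E)-(n-\nu)
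=3n-\nu,
$$
a contradiction.\vspace{0.3cm}

{\bf 5.4. Discrepancy 2.} The centre is an $A_k$ point with
$k\geqslant3$. There are linear coordinates in which the quadratic part
of $F$ is $xy+z^2$, and a quadratic form $q(x,w)$, such that
$x,w,z,g=y-q$ are coordinates of weights $1,1,2,3$. If $q=0$, then $y$
has order 3. As $H-E$ is nef and $E^3=\frac23$, we get
$$
0\leqslant(nH-\nu E)(H-3E)(H-E)=4n-2\nu,
$$
a contradiction. So $q\neq0$.

Modulo $z^2$, $zg$ and terms of weight $\geqslant6$, write
$$
F\equiv g(x+f_2)+z(r_2+r_3)+f_4+f_5 ,
$$
where $f_i,r_i$ are forms of degree $i$ in $x,w$. Here $q\mid f_5$, and
$q,f_2,r_2,r_3,f_4,f_5/q$ are independent parameters on the set of
quartics with such a point. That set has codimension 3, and the choice
of $\Pi$ depends on one parameter.

Since $P_3\geqslant5$, there is a polynomial $C$ of degree
$\leqslant3$, not a cubic form in $y,z$, such that
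$C\equiv(u_0+u_1)F$ modulo weight $\geqslant6$. Here $u_0$ is a
constant and $u_1$ is a linear form in $x,w$. Substitute $y=g+q$ into
$C=\sum y^iz^kC_{ik}(x,w)$. If $u_0=u_1=0$, the coefficients of
$z^2,zg,z,g$ and 1 show that $C$ is a cubic form in $y,z$. So
$(u_0,u_1)\neq(0,0)$. Since $\deg C_{ik}\leqslant3-i-k$, comparison of
the coefficients of $z$, $g$ and 1 gives
$$
q\mid u_0r_3+u_1r_2,\qquad q^2\mid u_0f_5+u_1f_4,\qquad
q^2\mid u_0f_4-q(u_0f_2+u_1x).
$$
For $u_0=1$ and a fixed $u_1$ these are $2+2+4$ conditions. So this
case has codimension at least $3-1+8-2=8$.

For $u_0=0$ the relations say that $q$ is proportional to $xu_1$, that
$x\mid r_2$, and that $xq\mid f_4$. This is an irreducible family of
codimension at least $3-1+5=7$, and we take its general member. We may
assume that $q=xw$. Then $X\cap\Pi$ consists of the lines $L=\{x=0\}$
and $L'=\{w=0\}$ and of a conic $Q$ tangent to $L$ at the origin.

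Let $S$ be the section $z=\lambda y$, a K3 surface with Du Val points.
Give $w,x,y$ the weights $1,2,3$. The equation of $S$ is
$$
(x+\gamma w^2)(y-xw)+(\mbox{terms of weight}\geqslant6)=0,
$$
where $\gamma\neq0$ and the coefficient of $yw^3$ is general. So the
origin is an $A_5$ point $\bar x\bar y=w^6$, where $\bar x$ and
$\bar y$ start with the two factors displayed. Let $R_1,\dots,R_5$ be
the exceptional curves, with ${\rm ord}_{R_i}\bar x=i$. The curves
$L',L,Q$ meet $R_1,R_2,R_3$ respectively, and $Q$ meets $L'$ at one
further point, which is smooth on $S$.

Along $R_1$ the functions $x,w,z,g$ have orders at least $1,1,2,3$, and
$y$ has order 2. So $nH-\nu R_1$ is effective on the minimal
resolution, and $H\sim2R_1+N$, where $N$ is supported on the
$(-2)$-curves $R_2,\dots,R_5,L,L',Q$. These form the diagram
$\widetilde E_6$, with centre $R_3$ and arms $(R_2,L)$, $(R_4,R_5)$,
$(Q,L')$. Hence $N$ is not big. However,
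$$
\nu N\sim(\nu-2n)H+2(nH-\nu R_1)
$$
is big, because $\nu>2n$. This contradiction excludes the last case.

Q.E.D. for Theorems 1.1, 0.2 and 0.1.

\end{document}
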